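\documentclass[11pt]{article}
\usepackage{mathptmx,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmnl}{Theorem}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\Hy}{\mathbf H}
\newcommand{\G}{\mathbf G}
\newcommand{\Gad}{\overline{\mathbf G}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title{\textbf{Infinite towers of length equivalent manifolds}}
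\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $m\ge2$ we construct an infinite tower of closed hyperbolic $m$--manifolds that all have the same set of lengths of primitive closed geodesics. Such a tower exists over every congruence arithmetic hyperbolic manifold not of triality type. In contrast, a generic hyperbolic surface has no such tower, and only finitely many closed hyperbolic $m$--manifolds can share a set of Laplace eigenvalues. These results answer two questions of Leininger, McReynolds, Neumann and Reid.
\end{abstract}

\section{Introduction}

Let $M$ be a Riemannian manifold. Its \textbf{length set} $L(M)$ is the set of lengths of its closed geodesics. Its \textbf{primitive length set} $L_p(M)$ is the set of lengths of those closed geodesics that are not iterates of shorter ones. When $M$ is closed, its \textbf{eigenvalue set} $E(M)$ is the set of eigenvalues of the Laplacian on functions. None of these sets records multiplicities. Manifolds are called \textbf{length}, \textbf{primitive length} or \textbf{eigenvalue equivalent} when the corresponding sets agree. Since $L(M)$ consists of the positive integer multiples of elements of $L_p(M)$, the second relation implies the first. Throughout, manifolds are connected and surfaces are orientable.

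Leininger, McReynolds, Neumann and Reid \cite{LMNR} proved that every finite volume hyperbolic manifold has pairs of primitive length equivalent covers with unbounded volume ratio. They proved the same for eigenvalue equivalence. When the fundamental group is large, they obtained towers of any finite height, but the common length set depends on the tower. They asked whether \emph{infinitely many} closed hyperbolic $m$--manifolds can be pairwise equivalent in any of the three senses \cite[\S6.4]{LMNR}.

Infinite length equivalent families are known in the presence of cusps. Schmutz \cite{Sc} found some in the commensurability class of the modular group. Lakeland \cite{La} found further ones there and in the Bianchi groups, using parabolic elements to produce arithmetic progressions of traces. We know of no earlier infinite family of closed hyperbolic manifolds. The group theoretic approach suggested in \cite{LMNR} would require a counterexample to a conjecture of Neumann and Praeger, which remains open \cite{Ha}.

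Our main result replaces the pairs of \cite{LMNR} by a single infinite tower. Congruence manifolds are defined in \S\ref{s:cong}. Every arithmetic hyperbolic manifold is commensurable with one, and triality type occurs only in dimension $7$.

\begin{thm}\label{T:tower}
Let $M$ be a congruence arithmetic hyperbolic $m$--manifold, $m\geq2$, not of triality type. Then there is an infinite tower of finite covers
\[ \cdots\longrightarrow M_2\longrightarrow M_1\longrightarrow M_0\longrightarrow M \]
such that
\begin{itemize}
\item[(a)] $L_p(M_j)=L_p(M_0)$ and $L(M_j)=L(M_0)$ for all $j$,
\item[(b)] $\vol(M_j)\to\infty$.
\end{itemize}
In particular, for every $m\ge2$ there are infinitely many pairwise primitive length equivalent closed hyperbolic $m$--manifolds.
\end{thm}

For eigenvalues the question has the opposite answer.

\begin{thm}\label{T:eigen}
Let $m\ge2$ and $\Lambda>(m-1)^2/4$.
\begin{itemize}
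\item[(a)] The diameter of a closed hyperbolic $m$--manifold $M$ is bounded in terms of $m$, $\Lambda$ and the cardinality of $E(M)\cap[0,\Lambda]$.
\item[(b)] Up to isometry, only finitely many closed hyperbolic $m$--manifolds have a given eigenvalue set.
\end{itemize}
Moreover, any closed Riemannian manifold has only finitely many finite covers with a given eigenvalue set.
\end{thm}

One would like Theorem \ref{T:tower} to hold for all hyperbolic manifolds, as the theorems of \cite{LMNR} do. This is false.

\begin{thm}\label{T:generic}
Let $M$ be a closed hyperbolic surface of genus $g$, lying outside a certain countable union of proper real analytic subsets of Teichm\"uller space. Then only finitely many finite covers of $M$ have a given primitive length set.
\end{thm}

What does hold for all hyperbolic manifolds is the following. By Theorems \ref{T:eigen} and \ref{T:generic}, neither (a) nor (b) extends to $r=\infty$.

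\begin{thm}\label{T:finite}
Let $M$ be a finite volume hyperbolic $m$--manifold and let $r\ge1$. There is a tower of finite covers $M_r\to\dots\to M_0\to M$, with each $M_{j+1}\to M_j$ of degree $2$, such that for every Riemannian metric on $M$ and all $j$,
\begin{itemize}
\item[(a)] $L_p(M_j)=L_p(M_0)$,
\item[(b)] $E(M_j)=E(M_0)$ if $M$ is closed.
\end{itemize}
\end{thm}

Covers with both properties and large volume ratio were obtained in \cite{LMNR} for $m\neq3,4,5$. For $m=3$ they now follow from \cite{LMNR} and Agol's work \cite{Ag}, so the new dimensions are $4$ and $5$.

The construction of \cite{LMNR} matches closed geodesics by conjugating within $\pi_1(M)$. To prove Theorem \ref{T:tower} we conjugate in the commensurator as well. This moves any element of a suitable congruence subgroup out of the kernel of a character of order $p$. Elements outside that kernel lift to an entire tower of covers, by Sylow's theorem. These covers resemble the exceptional covers of \cite{FGS}. We use cohomology to make their degrees grow.

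Theorems \ref{T:tower} and \ref{T:finite} are proved in \S\S\ref{s:equiv}--\ref{s:coh}, and the two finiteness theorems in \S\ref{s:fin}. The last section gives a further consequence and lists the cases left open.

\section{Equivalence of covers}\label{s:equiv}

Let $N\to M$ be a finite Riemannian cover, and let $c$ be a primitive closed geodesic of $M$, of length $\ell(c)$. The primitive closed geodesics of $N$ above $c$ correspond to the cycles of $[c]$ on $\pi_1(M)/\pi_1(N)$. Hence
\begin{equation}\label{e:cycles}
L_p(N)=\{\,n\,\ell(c)\ :\ c\text{ is primitive and }[c]\text{ has a cycle of length }n\,\}.
\end{equation}

\subsection{Congruence subgroups}\label{s:cong}

Let $k$ be a number field. Let $\G$ be an absolutely almost simple, simply connected $k$--group with an epimorphism $\G(k\otimes\R)\to\Isom^+(\Hy^m)$ whose kernel is compact. A \textbf{congruence subgroup} is a group $\G(k)\cap K$, where $K$ is a compact open subgroup of the finite adelic group $\G(\A_f)$. A hyperbolic manifold $M$ is a \textbf{congruence arithmetic manifold} if, for some such $\G$, the group $\pi_1(M)$ contains the image of a congruence subgroup. It is \textbf{of triality type} if $\G$ has type ${}^3D_4$ or ${}^6D_4$.

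We will often use strong approximation: $\G(k)$ is dense in $\G(\A_f)$ \cite[Ch.~7]{PlR}. We write $\Gad$ for the adjoint group. The group $\Gad(k)$ embeds in $\Isom(\Hy^m)$, so its conjugation action on $\G(k)$ preserves translation lengths.

Fix $\Gamma=\G(k)\cap K$, where $K=\prod K_\fp$ is small enough that $\Gamma$ is torsion-free and embeds in $\pi_1(M)$. If some congruence subgroup has positive first Betti number, we also arrange that $b_1(\Gamma)>0$.

Fix a maximal $k$--torus $\mathbf T<\Gad$ and a finite extension $k'/k$ that splits it. Away from a finite set $\Sigma$ of rational primes, the following hold: $\G$ has a semisimple integral model with $K_\fp=\G(\mathcal O_\fp)$, and $\mathbf T$ extends to a maximal torus of the adjoint model, split over the integers of $k'$. For $\fp$ away from $\Sigma$, let $K_\fp(r)$ be the kernel of reduction modulo $\fp^r$. For an ideal $\fa$ prime to $\Sigma$, let $\Gamma(\fa)\lhd\Gamma$ be the kernel of reduction modulo $\fa$. We denote by $p,q$ the rational primes below $\fp,\fq$, and by $\mathfrak g$ the Lie algebra of $\G$.

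\begin{lemma}\label{L:good}
There is a finite Galois extension $F/\Q$, containing $k$, with the following property. If $p$ is sufficiently large and splits completely in $F$, then for every $\fp\mid p$:
\begin{itemize}
\item[(i)] $\G$ splits over $k_\fp=\Q_p$, and $K_\fp$ acts irreducibly on $K_\fp(r)/K_\fp(r+1)\cong\mathfrak g(\F_p)$ for all $r\geq1$.
\item[(ii)] There is $b_\fp\in\Gad(k)$, generating an unbounded subgroup of $\Gad(k_\fp)$, with
\[ b_\fp^{\pm1}\,K_\fp(r+1)\,b_\fp^{\mp1}\subset K_\fp(r)\qquad(r\ge1). \]
For each $\fq\ne\fp$ it normalizes $K_\fq$, and also the groups $K_\fq(r)$ when these are defined.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is standard as soon as $F\supset k'$.

The root system of $\G$ is classical, so it has a minuscule coweight. This is a nonzero cocharacter $\mu$ of $\mathbf T$, defined over $k'$, with $|\langle\alpha,\mu\rangle|\le1$ for every root $\alpha$. For $x\in k'^\times$ put $b(x)=N_{k'/k}(\mu(x))\in\mathbf T(k)$. The normalizer of $K_\fq$ in $\Gad(k_\fq)$ is open. So there is an ideal $\mathfrak m$ of $k'$ such that, whenever $x\equiv1\bmod\mathfrak m$, the element $b(x)$ normalizes $K_\fq$ for all $\fq$ above $\Sigma$. Take $F$ to contain the ray class field of $k'$ modulo $\mathfrak m$.

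If $p$ is large and splits completely in $F$, then a prime of $k'$ above $\fp$ has a generator $x\equiv1\bmod\mathfrak m$. Put $b_\fp=b(x)$. This element is integral at every $\fq\neq\fp$ away from $\Sigma$, and at $\fp$ it lies in $\mu(p)\mathbf T(\Z_p)$. Since $K_\fp(r)=\exp(p^r\mathfrak g(\Z_p))$, part (ii) follows from the choice of $\mu$.
\end{proof}

We call these primes $p$ and $\fp$ \textbf{good}. We may assume that every good $p$ is at least $5$.

\subsection{A criterion for primitive length equivalence}

In this subsection $\fa$ is an ideal whose prime factors are all good, $\fp$ is one of these factors, and
\[ \chi\colon\Gamma(\fa)\longrightarrow\Z/p\Z \]
is a nonzero homomorphism that vanishes on $\Gamma(\fa\fp)$. Let $\Pi$ be the set of rational primes below the factors of $\fa$. A \textbf{$\Pi$--number} is a positive integer with no prime factor outside $\Pi$.

\begin{lemma}\label{L:move}
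Let $\delta$ be a primitive loxodromic element of $\Gamma(\fa)$ and let $n$ be a $\Pi$--number. Then $\delta^n$ is conjugate under $\Gad(k)$ to a primitive element $\gamma$ of $\Gamma(\fa)$ with $\chi(\gamma)\ne0$.
\end{lemma}

\begin{proof}
For $\fq\mid\fa$, let $B_\fq<\Gad(k)$ be generated by $b_\fq$ and the image of $\Gamma$. We claim that every nontrivial $\eta\in\Gamma(\fa)$ has a $B_\fq$--conjugate in $\Gamma(\fa)\setminus\Gamma(\fa\fq)$.

Suppose not. Conjugation by $b_\fq^{\pm1}$ or by an element of $\Gamma$ sends $\Gamma(\fa\fq)$ into $\Gamma(\fa)$. By induction on word length, all $B_\fq$--conjugates of $\eta$ then lie in $\Gamma(\fa\fq)$. Now $B_\fq$ contains the lattice $\Gamma$ with infinite index, so it is not discrete in $\Isom(\Hy^m)$. By Borel density, its closure contains $\Isom^+(\Hy^m)$. Thus the conjugacy class of $\eta$ under this connected centreless group is discrete. This forces $\eta=1$, and the claim follows.

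Apply the claim for each $\fq\mid\fa$ in turn, starting from $\delta^n$. Since $B_\fq$ preserves the congruence filtrations at the other primes, we obtain an element $\gamma=g\delta^ng^{-1}\in\Gamma(\fa)$ that lies in none of the groups $\Gamma(\fa\fq)$ with $\fq\mid\fa$. By strong approximation and Lemma \ref{L:good}(i), $\Gamma(\fa)/\Gamma(\fa\fp)$ is an irreducible $\Gamma$--module. So after one more conjugation by an element of $\Gamma$, we also have $\chi(\gamma)\neq0$. Note that $g$ normalizes $K_\fq$ for all $\fq\nmid\fa$.

It remains to show that $\gamma$ is primitive. Suppose $\gamma=\epsilon_1^t$ with $\epsilon_1\in\Gamma(\fa)$ and $t$ prime. For $\fq\mid\fa$ the group $\Gamma(\fa)/\Gamma(\fa\fq)$ has exponent $q$, so $t\notin\Pi$. Put $\epsilon=g^{-1}\epsilon_1g\in\G(k)$. For $\fq\nmid\fa$ we have $\epsilon\in K_\fq$. For $\fq\mid\fa$, the closure of $\langle\epsilon\rangle$ in $\G(k_\fq)$ is a pro-$q$ group, so it is topologically generated by $\epsilon^t=\delta^n$. Hence $\epsilon\in\Gamma(\fa)$. But $\epsilon$ preserves the axis of $\delta$, whose stabilizer in $\Gamma(\fa)$ is $\langle\delta\rangle$. Therefore $t\mid n$, contradicting $t\notin\Pi$.
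\end{proof}

\begin{prop}\label{P:sylow}
Let $\Delta<\ker\chi$ be normal in $\Gamma(\fa)$. Suppose that the order of $G=\Gamma(\fa)/\Delta$ is a $\Pi$--number not divisible by $p^2$. Let $\Gamma'<\Gamma(\fa)$ be the preimage of the normalizer of a Sylow $p$--subgroup of $G$. Then $\Gamma'\backslash\Hy^m$ and $\Gamma(\fa)\backslash\Hy^m$ are primitive length equivalent.
\end{prop}

\begin{proof}
Let $\mathcal L$ be the set of numbers $n\ell(\delta)$, with $\delta$ and $n$ as in Lemma \ref{L:move}. Cycle lengths divide $|G|$, so by \eqref{e:cycles} both primitive length sets are contained in $\mathcal L$.

Conversely, by Lemma \ref{L:move} each element of $\mathcal L$ is the length of a primitive $\gamma\in\Gamma(\fa)$ with $\chi(\gamma)\ne0$. The image of $\gamma$ in $G$ has order divisible by $p$, so one of its powers generates a Sylow $p$--subgroup. The image of $\gamma$ normalizes this subgroup. By Sylow's theorem, $\gamma$ is conjugate in $\Gamma(\fa)$ to an element of $\Gamma'$, and this element is primitive in $\Gamma'$.
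\end{proof}

\section{Construction of the towers}\label{s:towers}

\subsection{Cohomology classes}

To apply Proposition \ref{P:sylow} we need quotients with many Sylow $p$--subgroups. We obtain them by translating cohomology classes by the commensurator, a familiar device in the study of virtual Betti numbers (see \cite{Ve}).

For a field $\F$, put
\[ \cH(\F)=\varinjlim\ \Hom(\Delta,\F), \]
where $\Delta$ runs over the congruence subgroups and the maps are restrictions. A class is \textbf{defined on} $\Delta$ if it comes from $\Hom(\Delta,\F)$.

The group $\G(k)$ acts on $\cH(\F)$ by conjugation, and $\Delta$ fixes the classes defined on it. By strong approximation, the action extends to $\G(\A_f)$. If $U$ is compact open and $\phi$ is defined on $\G(k)\cap U$, then $U$ fixes $\phi$, and $g\phi$ is defined on $\G(k)\cap gUg^{-1}$. The transfer map gives a partial converse:
\begin{itemize}
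\item[$(*)$] Let $\Delta'\lhd\Delta$ be congruence subgroups with $[\Delta:\Delta']$ invertible in $\F$. Then a class defined on $\Delta'$ and fixed by $\Delta$ is defined on $\Delta$.
\end{itemize}

\begin{prop}\label{P:coh}
Suppose $\G$ is not of triality type. Then there are a good rational prime $l$ and a field $\F\in\{\Q,\F_l\}$ such that
\begin{itemize}
\item[(i)] for some $i\ge1$, there is a nonzero class in $\cH(\F)$ defined on $\Gamma(l^i)$;
\item[(ii)] every nonzero class in $\cH(\F)$ is moved by $\G(k_\fp)$ for infinitely many good $\fp$.
\end{itemize}
\end{prop}

We prove this in \S\ref{s:coh}.

\subsection{Infinite towers}

\begin{proof}[Proof of Theorem \ref{T:tower}]
Take $l$, $\F$, $i$ and a nonzero class $\phi$ defined on $\Gamma(l^i)$, as in Proposition \ref{P:coh}. Recall that for good $\fp$, every proper normal subgroup of $\G(k_\fp)$ is central.

\smallskip
\textbf{Step 1. The character.} Choose a good $\fp\nmid l$ such that $\G(k_\fp)$ moves $\phi$, and let $W$ be the span of the orbit $\G(k_\fp)\phi$. Each class in $W$ is defined on $\Gamma(l^i\fp^n)$ for some $n$. The kernel of the action of $\G(k_\fp)$ on $W$ is central, so $K_\fp(1)$ acts nontrivially. Hence there is $r\geq1$ such that $K_\fp(r)$ acts nontrivially on the space of $K_\fp(r+1)$--fixed vectors in $W$.

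By Maschke's theorem, this space contains a nontrivial irreducible module for the elementary abelian $p$--group $K_\fp(r)/K_\fp(r+1)$. The action on this module factors faithfully through a surjection $\chi\colon K_\fp(r)\to\Z/p\Z$. Let $\phi_1$ be a nonzero vector in the module. By $(*)$, it is defined on $\Gamma(l^i\fp^r)\cap\ker\chi$. Choose $s\in K_\fp(r)$ with $\chi(s)=1$. Then
\[ \psi=s\phi_1-\phi_1\neq0. \]

\textbf{Step 2. Growth of homology.} Choose a good $\fq\nmid lp$ such that $\G(k_\fq)$ moves $\psi$. The span of $\G(k_\fq)\psi$ is infinite dimensional, since otherwise the kernel of the action on it would be open. For $j\ge1$ put
\[ \Theta_j=\Gamma(l^i\fp^r\fq^j),\qquad \Theta_j'=\Theta_j\cap\ker\chi,\qquad A_j=H_1(\Theta_j';\F_l). \]
Let $\sigma$ be the generator of $\Theta_j/\Theta'_j\cong\Z/p\Z$ with $\chi(\sigma)=1$.

For $g\in\G(k_\fq)$, the class $g\phi_1$ is defined on $\Theta_j'$ for all large $j$, and $\sigma$ then acts on it as $s$ does. Since $s$ commutes with $g$, we have $(s-1)g\phi_1=g\psi$. Thus the rank of $\sigma-1$ on $\Hom(\Theta'_j,\F)$ tends to infinity with $j$. We conclude that
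\begin{equation}\label{e:growth}
|(\sigma-1)A_j|\longrightarrow\infty .
\end{equation}
For $\F=\F_l$ this follows by duality. For $\F=\Q$ it follows because $p\ne l$, so that $H_1(\Theta_j';\Z_l)$ is the direct sum of the kernel and the image of $\sigma-1$.

\smallskip
\textbf{Step 3. The covers.} Put $\fa=l^i\fp^r\fq$, so that $\Gamma(\fa)=\Theta_1$ and $\Pi=\{l,p,q\}$. The kernels $\Delta_j$ of the maps $\Theta_j'\to A_j$ form a descending chain of normal subgroups of $\Gamma(\fa)$. Each quotient $G_j=\Gamma(\fa)/\Delta_j$ has order of the form $p\,q^al^b$. Choose Sylow $p$--subgroups $P_j<G_j$ such that $P_{j+1}$ maps onto $P_j$, and let $\Gamma_j<\Gamma(\fa)$ be the preimage of the normalizer of $P_j$. Then $\Gamma_{j+1}\subset\Gamma_j$. Set
\[ M_0=\Gamma(\fa)\backslash\Hy^m,\qquad M_j=\Gamma_j\backslash\Hy^m. \]
Part (a) follows from Proposition \ref{P:sylow}.

The degree of $M_j\to M_0$ is the number of Sylow $p$--subgroups of $G_j$. The normal subgroup $\Theta_j/\Delta_j$ has index prime to $p$, so $P_j$ is generated by a lift of $\sigma$. This lift has $|(\sigma-1)A_j|$ conjugates under $A_j$. They all satisfy $\chi=1$, so they generate distinct subgroups. Part (b) now follows from \eqref{e:growth}.

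For the last assertion, take $\G=\mathrm{Spin}(x_1^2+\dots+x_m^2-\sqrt2\,x_{m+1}^2)$ over $\Q(\sqrt2)$ if $m\ne3$. If $m=3$, take the norm one group of a quaternion division algebra over $\Q(\sqrt{-1})$.
\end{proof}

\subsection{Finite towers}

\begin{proof}[Proof of Theorem \ref{T:finite}]
We follow the method of \cite{LMNR}, with a different finite group. Let $V<\F_2^5$ be the space of vectors of even weight, and put
\[ G=V\rtimes\Alt(5),\qquad H_1=\langle11000\rangle,\qquad H_2=\langle11000,\,01100\rangle. \]
Consider the chain of subgroups $H_1^j\times H_2^{r-j}$ of $G^r$, for $0\le j\le r$.

The cycle of $g\in G$ through $xH_i$ has length $[\langle g\rangle:\langle g\rangle\cap xH_ix^{-1}]$. All nonzero elements of $H_i$ have weight $2$, and the ten vectors of weight $2$ form one conjugacy class. Let $o$ be the order of $g$. The set of its cycle lengths on $G/H_i$ is therefore $\{o,o/2\}$ if $\langle g\rangle$ contains a vector of weight $2$, and $\{o\}$ otherwise. This does not depend on $i$. Cycle lengths in a product action are least common multiples of cycle lengths in the factors. So by \eqref{e:cycles}, covers associated with our chain satisfy (a).

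Identify $V$ with its dual by the dot product. The $\Alt(5)$--orbits on $V$ are given by the weights $0$, $2$ and $4$, and $H_2^\perp$ contains $00000$, $00011$ and $11110$. So every irreducible representation of $G$ has a nonzero $H_2$--fixed vector. Hence every irreducible representation of $G^r$ has a nonzero $H_2^r$--fixed vector. Applied to the eigenspaces of a regular $G^r$--cover, this shows that covers associated with our chain satisfy (b).

It remains to map a finite index subgroup of $\pi_1(M)$ onto $G^r$. For $m\le3$ this is possible because $\pi_1(M)$ virtually surjects a non-abelian free group \cite{Ag,CLR}. Let $m\ge4$. By strong approximation (\cite{We}; see \cite[\S3.2]{LMNR}), a finite index subgroup surjects simple orthogonal groups of degree $m+1$ over finite fields of infinitely many odd characteristics. It therefore surjects a product of $r$ pairwise non-isomorphic such groups. Each factor contains a group $\Omega_5(\F_q)$. This in turn contains the perfect group $G$, acting by signed permutation matrices. Now take the preimage of $G^r$.
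\end{proof}

\section{Proof of Proposition \ref{P:coh}}\label{s:coh}

If $m\ne3$ and $\G$ is not of triality type, then some congruence subgroup has positive first Betti number \cite{Mi,LM,RV,BC1}; see also the summary in \cite{AS}. The same holds for cusped $3$--manifolds, because they have torus boundary. So the two cases below are exhaustive. In both, the proof of (ii) is modelled on the deduction of Ihara's lemma from properties of $S$--arithmetic groups \cite{Ri}.

\medskip
\textbf{Case 1. $b_1(\Gamma)>0$.} Take $\F=\Q$, any good $l$, and $i=1$. Restriction to a finite index subgroup is injective on $\Hom(\,\cdot\,,\Q)$, so (i) holds.

For (ii), let $\psi\ne0$ be defined on $\G(k)\cap U$, with $U=\prod U_\fq$. Let $\fp$ be any good prime with $U_\fp=K_\fp$, and suppose that $\G(k_\fp)$ fixes $\psi$. Then so does
\[ \Gamma^*=\G(k)\cap\Big(\G(k_\fp)\times\prod_{\fq\ne\fp}U_\fq\Big). \]
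This group is dense in $\G(k_\fp)$, so it acts on the Bruhat--Tits building with a chamber as strict fundamental domain. The building is simply connected. Hence $\Gamma^*$ is the direct limit of the stabilizers of the faces of that chamber.

These stabilizers are congruence subgroups. By $(*)$, the class $\psi$ is represented on each of them by a homomorphism, and this homomorphism is unique. So these homomorphisms are compatible, and they define a nonzero homomorphism $\Gamma^*\to\Q$. But $\Gamma^*$ is an irreducible $S$--arithmetic lattice of total rank at least $2$. It has finite abelianization by Margulis' normal subgroup theorem \cite{Ma}, a contradiction.

\medskip
\textbf{Case 2. $m=3$ and $\Gamma$ is cocompact.} Here $\G=\SL_1(D)$ for a quaternion algebra $D$, and $n=[k:\Q]\ge2$. Almost all $K_\fq$ are perfect, and each $K_\fq$ is virtually pro-$q$. So we can choose a good $l$ such that no $K_\fq$ with $\fq\nmid l$ maps continuously onto $\F_l$. Take $\F=\F_l$. All cohomology below has these coefficients.

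For (i) we adapt an argument of Lubotzky \cite{Lu}. Put $P(j)=\prod_{\fq\mid l}K_\fq(j)$. The pro-$l$ completion of $\Gamma(l)$ surjects $P(1)$. Let $N$ be the kernel.

The group $P(1)$ is a product of $n$ copies of the first congruence subgroup of $\SL_2(\Z_l)$, and each copy has three-dimensional $H^1$. The K\"unneth formula gives
\[ \dim H^1(P(1))=3n,\qquad \dim H^2(P(1))\ge 9\binom n2>3n. \]
On the other hand, $H^1$ of a group equals $H^1$ of its pro-$l$ completion, and $H^2$ of the completion injects into $H^2$ of the group. Poincar\'e duality gives $\dim H^2(\Gamma(l))=\dim H^1(\Gamma(l))$. Therefore $N\ne1$.

A nonzero continuous homomorphism $N\to\F_l$ extends to an open subgroup containing $N$. We may take this subgroup to be the preimage of some $P(i)$. Restricting the extension gives a homomorphism $\phi\colon\Gamma(l^i)\to\F_l$ that is nonzero on $\Gamma(l^j)$ for every $j\geq i$. If $\phi$ vanished on a congruence subgroup, it would extend continuously to $P(i)\times\prod_{\fq\nmid l}K_\fq$. The extension would be zero on the second factor by the choice of $l$, so $\phi$ would vanish on some $\Gamma(l^j)$. This proves (i).

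For (ii) we use the following case of a theorem of Rapinchuk \cite{Ra}, which extends one of Prasad and Rapinchuk \cite{PR}. These theorems assume the Margulis--Platonov conjecture, which is known for $\SL_1(D)$ \cite[Ch.~9]{PlR}.

\begin{thmnl}
Let $S$ be a set of primes of $k$ of positive Dirichlet density, at none of which $D$ ramifies. Then every finite index subgroup of an $S$--arithmetic subgroup of $\SL_1(D)$ contains an $S$--congruence subgroup.
\end{thmnl}

Let $\psi\colon\Delta\to\F_l$ represent a nonzero class, where $\Delta=\G(k)\cap U$ and $U=\prod U_\fq$. Suppose that this class is fixed by $\G(k_\fp)$ for all but finitely many good $\fp$. Let $S$ be the set of good $\fp$ such that $\G(k_\fp)$ fixes the class, $U_\fp=K_\fp$, and $l\nmid p-1$. The odd prime $l$ is unramified in $F$, so $F$ contains no primitive $l$th root of unity. By Chebotarev's theorem, $S$ has positive density. Put
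\[ \Gamma^*=\{\gamma\in\G(k):\gamma\in U_\fq\text{ for all }\fq\notin S\}. \]
It suffices to extend $\psi$ to a homomorphism on $\Gamma^*$. Indeed, the theorem then shows that $\psi$ vanishes on a congruence subgroup, which is a contradiction.

Since $\Gamma^*$ fixes the class of $\psi$, the intersections of $\ker\psi$ with congruence subgroups form a base at the identity for a group topology on $\Gamma^*$. Its completion is a central extension
\[ 1\longrightarrow\F_l\longrightarrow J\longrightarrow\G(\A_S)\times\prod_{\fq\notin S}U_\fq\longrightarrow1, \]
where $\G(\A_S)$ is the restricted product over $S$. The closure of $\Delta$ in $J$ is $\F_l\times U$, and the first projection restricts to $\psi$.

Let $\fp\in S$. The field $\Q_p$ has no primitive $l$th root of unity, so by Moore's theorem \cite{Mo} the extension splits over $\G(k_\fp)=\SL_2(\Q_p)$. The image $J_\fp$ of the splitting is the commutator subgroup of the preimage of $\G(k_\fp)$. Thus $J_\fp$ is normal in $J$, and it contains the perfect group $0\times K_\fp$.

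For each finite $S_0\subset S$, the preimage of $\prod_{\fp\in S_0}\G(k_\fp)\times\prod_{\fq\notin S_0}U_\fq$ is therefore the direct product
\[ \F_l\times\prod_{\fp\in S_0}J_\fp\times\prod_{\fq\notin S_0}U_\fq . \]
These groups exhaust $J$, and their projections to $\F_l$ are compatible. This gives the required extension of $\psi$.\qed

\begin{rem}
The earlier theorem of \cite{PR}, where $S$ must contain almost all of a generalized arithmetic progression, is enough here. Choose $F$ to contain the roots of unity of order $n!$. Then $S$ contains almost all primes of $k$ that split completely in $F$ and whose norm is a primitive root modulo $l$.
\end{rem}

\section{Finiteness theorems}\label{s:fin}

\subsection{Eigenvalue equivalence}

The diameter of a finite connected graph is less than its number of distinct eigenvalues. Theorem \ref{T:eigen}(a) is an analogue of this fact, which we prove by taking geometric limits. For such limits and for the thick--thin decomposition, see \cite[Ch.~D, E]{BP}. We write $\spec(Y)$ for the $L^2$--spectrum of the Laplacian on a complete manifold $Y$, and $\lambda_0(Y)$ for its minimum.

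\begin{lemma}\label{L:limit}
Suppose that complete pointed manifolds $(Y_j,y_j)$ converge smoothly to a complete pointed manifold $(Y',y')$, and let $\lambda\in\spec(Y')$. Then the distance from $\lambda$ to $\spec(Y_j)$ tends to $0$. If all $Y_j$ equal $Y$ and $y_j\to\infty$, then $\lambda$ lies in the essential spectrum of $Y$.
\end{lemma}

\begin{proof}
The Laplacian of $Y'$ is essentially self-adjoint on $C_c^\infty(Y')$. So for each $\varepsilon>0$ there is $f\in C_c^\infty(Y')$ with $\|(\Delta-\lambda)f\|<\varepsilon\|f\|$. For large $j$, the function $f$ transplants to a function on $Y_j$ that satisfies the same inequality and is supported within a bounded distance of $y_j$. Both assertions follow from Weyl's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:eigen}]
(a) Suppose that the diameters of closed hyperbolic $m$--manifolds $M_j$ tend to infinity, while the sets $E(M_j)\cap[0,\Lambda]$ have bounded cardinality. After passing to a subsequence, these sets converge to a finite set $Z$. Let $\mathcal Y$ be the class of complete non-compact hyperbolic $m$--manifolds $Y$ with
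\[ \spec(Y)\cap[0,\Lambda)\subset Z. \]
With base points in the thick parts, a subsequence of the $M_j$ has a non-compact geometric limit. This limit lies in $\mathcal Y$ by Lemma \ref{L:limit}, so $\mathcal Y$ is nonempty.

Every $Y\in\mathcal Y$ satisfies $\lambda_0(Y)\le\lambda_0(\Hy^m)=(m-1)^2/4$, and so $\lambda_0(Y)\in Z$. Choose $Y\in\mathcal Y$ with $\lambda_0(Y)$ maximal. Being isolated in the spectrum, $\lambda_0(Y)$ is an eigenvalue. Being the bottom of the spectrum, it is simple. It is therefore not in the essential spectrum.

If the thick part of $Y$ were compact, then $Y$ would have finite volume and a cusp. Its spectrum would then contain $[(m-1)^2/4,\infty)$, which is impossible. So there are points $y_j\to\infty$ in the thick part. A subsequence of $(Y,y_j)$ has a non-compact limit $Y'$. By Lemma \ref{L:limit}, $\spec(Y')$ is contained in the essential spectrum of $Y$. Hence $Y'\in\mathcal Y$ and $\lambda_0(Y')>\lambda_0(Y)$, contradicting maximality.

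(b) Suppose that infinitely many pairwise non-isometric $M_j$ have the same eigenvalue set $E$. By (a), a subsequence converges smoothly to a closed manifold $Y$. For $m\ge3$ this contradicts Mostow rigidity.

Let $m=2$. For each $i$, the $i$th eigenvalue of $M_j$, counted with multiplicity, converges to that of $Y$. It is eventually constant, since $E$ is closed and discrete. Buser and Courtois \cite{BuC} proved that surfaces of genus $g$ and injectivity radius at least $\varepsilon$ are isospectral once their first $n(g,\varepsilon)$ eigenvalues agree. So infinitely many $M_j$ are isospectral. This contradicts McKean's theorem that isospectral sets of closed hyperbolic surfaces are finite \cite{Mc}.

Finally, let $M$ be any closed Riemannian manifold, with universal cover $\widetilde M$. Infinitely many finite covers of $M$ must have unbounded degree. Every sequence of pointed covers of $M$ subconverges to a pointed cover, and every cover $Y$ satisfies $\lambda_0(Y)\le\lambda_0(\widetilde M)$. So the proof of (a) applies, with $\Lambda>\lambda_0(\widetilde M)$, with $\mathcal Y$ consisting of infinite covers of $M$, and with no restriction on base points.
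\end{proof}

\subsection{Generic surfaces}

Let $\pi$ be the fundamental group of a closed surface of genus $g\geq2$. For $\gamma\in\pi$, let $\ell_\gamma$ be its length function on Teichm\"uller space. Non-conjugate elements can have the same length function, so we need curves for which such coincidences are controlled. We find them by reading a curve off from the coefficients of its trace, as is done for free groups in \cite{Ho,GR}.

\begin{prop}\label{P:rigid}
Let $\pi\to G$ be a surjection onto a finite group, and let $x\in G$. There is a primitive $\gamma\in\pi$, mapping to a conjugate of $x$, with the following property. If $\delta\in\pi$ is primitive and $a\ell_\gamma=b\ell_\delta$ identically, with $a,b$ positive integers, then $a\le(12g-12)b$.
\end{prop}

\begin{proof}
Fix a pants decomposition. Let $X(R,s)$ be the surface whose cuffs all have length $2R$ and twist $s$. Each pair of pants is cut into two right-angled hexagons by three \textbf{seams}, of a common length $d=d(R)$. We normalize the twists so that the feet of the seams match up across each cuff when $s=0$. There are $12g-12$ oriented seams.

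In a hexagon, the open $d/2$--neighbourhoods of the three cuff sides are disjoint, so each of them misses the opposite seam. The boundary curves of a pair of pants thus have disjoint embedded open collars of width $d/2$, whose closures touch only at the midpoints of the seams. Consequently, a geodesic arc in a pair of pants that is orthogonal to the boundary at both ends has length at least $d$. Equality holds only for seams.

\smallskip
\textbf{Step 1. Normal forms.} Suppose a closed geodesic $\eta$ crosses the cuffs $N\geq1$ times. It is homotopic to a unique cyclic path that crosses the cuffs $N$ times and alternates between cuff segments and orthogonal arcs. Let $t_j$ be the lengths of the segments, counted positively to the left, and let $d_j$ be the lengths of the arcs. Twisting by $s$ adds $s$ to every $t_j$ and does not change the $d_j$. Following a frame along the path gives
\begin{equation}\label{e:trace}
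2\cosh\frac{\ell_\eta}2=\operatorname{Tr}\prod_{j=1}^N
\begin{pmatrix}e^{t_j/2}&0\\0&e^{-t_j/2}\end{pmatrix}
\begin{pmatrix}\cosh\frac{d_j}2&\sinh\frac{d_j}2\\[2pt] \sinh\frac{d_j}2&\cosh\frac{d_j}2\end{pmatrix}.
\end{equation}

Call $\eta$ a \textbf{seam curve} if all its arcs are seams. In that case $t_j=m_jR+s$ for integers $m_j$. An oriented seam and the integer following it determine the next oriented seam. The curve is a proper power exactly when its cyclic sequence of seams and integers has a period less than $N$.

\smallskip
\textbf{Step 2. The choice of $\gamma$.} In the regular $G$--cover of $X(R,0)$, form a directed graph as follows. Its vertices are the co-oriented lifted cuffs. Each oriented lifted seam is an edge from its initial cuff to its terminal cuff, both co-oriented in the direction of travel. A lifted cuff has equally many feet on its two sides, so in-degree equals out-degree at each vertex.

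Consider a hexagon with cuffs $A,B,C$, and write $+$ for the co-orientation pointing into it. Its seams give edges $A^+\to B^-\leftarrow C^+\to A^-$, and similarly for any ordering of $A,B,C$. So the vertices $A^\pm,B^\pm,C^\pm$ all lie in one component. Adjacent hexagons share a cuff, so the graph is connected. By the equality of degrees, it is strongly connected.

Take a long directed path from an edge to its translate by $x$, and join consecutive seams along the cuffs. Projecting, we obtain a seam curve $\gamma$, with $n\ge4$ seams, that maps to a conjugate of $x$. Adding multiples of $2|G|$ to its integers $m_1,\dots,m_n$ does not change its image in $G$. So we may assume that $m_1>0$ and $m_{j+1}>3m_j$ for $1\le j<n$. Then $\gamma$ is primitive. Moreover, a sum of at most three of the $m_j$, with repetitions allowed, determines its summands.

\smallskip
\textbf{Step 3. Comparison of traces.} Suppose that $\eta=\delta^b$ and $\gamma^a$ have the same length function. The right side of \eqref{e:trace} is a Laurent polynomial in $e^{s/2}$, with extreme exponents $\pm N$. The product of its two extreme coefficients is $\prod\cosh^2(d_j/2)$. Comparing $\eta$ with $\gamma^a$ gives $N=an$. Since every $d_j\ge d$, it also gives $d_j=d$ for all $j$. So $\eta$ is a seam curve. Let $m'_1,\dots,m'_N$ be its integers.

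Put $w=e^{-s}$, $y_j=e^{-m_j'R}$, $c=\tanh^2(d/2)$ and $u=c^{-1}-1>0$. After division by its leading term, the right side of \eqref{e:trace} becomes
\[ \sum_{I\subset\Z/N\Z}c^{\,|I|-e(I)}\,w^{|I|}\prod_{j\in I}y_j, \]
where $e(I)$ is the number of $j$ with $j,j+1\in I$. Let $e_1,e_2,e_3$ be the elementary symmetric functions of the $y_j$. The coefficients of $cw$, $(cw)^2$ and $(cw)^3$ are
\begin{gather*}
e_1,\qquad\qquad e_2+u\sum_jy_jy_{j+1},\\
e_3+u\sum_jy_jy_{j+1}(e_1-y_j-y_{j+1})+u^2\sum_jy_jy_{j+1}y_{j+2}.
\end{gather*}
For every $R>0$, these agree with the corresponding expressions for $\gamma^a$.

The first coefficient shows that $\eta$ and $\gamma^a$ have the same multiset of integers. The second then shows that they have the same multiset of sums of two consecutive integers. By Step 2, they have the same multiset of unordered consecutive pairs. The third now shows in the same way that they have the same multiset of unordered consecutive triples.

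Write $m_j'=m_{f(j)}$ with $f(j)\in\Z/n\Z$. We have proved that $f(j+1)=f(j)\pm1$ and $f(j+2)\ne f(j)$. Hence the sequence $m'_j$ has period $n$. Among the oriented seams of $\eta$ in positions $0,n,\dots,(12g-12)n$, two coincide. So the full sequence of seams and integers has a period of at most $(12g-12)n$. Since $\delta$ is primitive, the least period is $an/b$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:generic}]
Consider the equations $a\ell_\gamma=b\ell_\delta$, with $\gamma,\delta\in\pi$ and $a,b$ positive integers. Exclude the solution sets of all those that do not hold identically. Let $M$ lie in the complement, and let $N_0\to M$ be a cover of degree $h$. Let $N$ be any finite cover of $M$ with $L_p(N)=L_p(N_0)$, and let $G$ be the permutation group induced by $\pi$ on $\pi/\pi_1(N)$.

Suppose $x\in G$ has a cycle of length $a$, and take $\gamma$ from Proposition \ref{P:rigid}. By \eqref{e:cycles}, the number $a\ell_\gamma(M)$ lies in $L_p(N)$. So it equals $b\ell_\delta(M)$ for some primitive $\delta$ and some $b\le h$. By the choice of $M$, this equality holds identically, and therefore $a\le(12g-12)h$.

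Thus $G$ is a finite group with $2g$ generators and exponent dividing $((12g-12)h)!$. By Zelmanov's solution of the restricted Burnside problem \cite{Ze}, its order is bounded in terms of $g$ and $h$. This bounds the degree of $N$, which leaves finitely many covers.
\end{proof}

\section{Final remarks}

\subsection{Primitive lengths and eigenvalues}

It is asked in \cite[\S6.1]{LMNR} whether primitive length equivalent hyperbolic manifolds must be eigenvalue equivalent. The answer is no in every dimension. Indeed, by Theorem \ref{T:eigen}, a tower of closed manifolds from Theorem \ref{T:tower} realizes infinitely many eigenvalue sets.

\subsection{Complex hyperbolic manifolds}

When $b_1(\Gamma)>0$, the proof of Theorem \ref{T:tower} uses only that the symmetric space has rank one and that $\G$ is of classical type. So the theorem holds for every congruence arithmetic complex hyperbolic manifold having a congruence cover with positive first Betti number. Such manifolds were constructed by Kazhdan \cite{Ka}.

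\subsection{The remaining cases}

For an arithmetic manifold $M$ that is not congruence, our tower is commensurable with $M$ but need not cover it. In the triality case all congruence subgroups have $b_1=0$ \cite{BC2}, and we do not know whether Proposition \ref{P:coh} holds. Among non-arithmetic manifolds, we have excluded infinite towers only for generic surfaces.

\begin{ques}
Must a closed hyperbolic manifold with infinitely many pairwise primitive length equivalent finite covers be arithmetic?
\end{ques}

The proof of Theorem \ref{T:generic} uses primitivity in an essential way, to bound cycle lengths. We do not know whether that theorem holds with $L$ in place of $L_p$.

\end{document}
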